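\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Scholium}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}

\title{Two-sided Cwikel-Solomyak estimates on tori and Euclidean spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe all positive functions (and measures) $f$ on $\T^d$ and on $\R^d$ for which $(1-\Delta)^{-\frac d4}M_f(1-\Delta)^{-\frac d4}$ belongs to $\cL_{1,\infty}.$ The quasi-norm of this operator is equivalent to that of an explicit sequence built from the integrals of $f$ over dyadic cubes. We also find a necessary and sufficient condition for the Weyl asymptotics. The same method characterises the potentials $f\geq0$ on $\R^2$ for which $-\Delta-\alpha f$ has $O(\alpha)$ negative eigenvalues.
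\end{abstract}

\maketitle

\section{Introduction}

For $d\geq3$ and $f\geq0,$ the operator $-\Delta-\alpha f$ on $\R^d$ has $O(\alpha^{\frac d2})$ negative eigenvalues exactly when $f\in L_{\frac d2}(\R^d).$ This rests on the Cwikel-Lieb-Rozenblum inequality (see \cite{Cwikel}). The description breaks down in the critical case, where the order of the operator equals the dimension. The Birman-Schwinger principle then leads to the operator
$$T_f=(1-\Delta)^{-\frac d4}M_f(1-\Delta)^{-\frac d4}$$
on $L_2(X),$ where $X$ is $\T^d=\R^d/\Z^d$ or $\R^d$ and $M_f$ is multiplication by $f.$ One asks when its singular values $\mu(n,T_f)$ satisfy
$$\|T_f\|_{1,\infty}=\sup_{n\geq0}(n+1)\mu(n,T_f)<\infty.$$

Let $L_M=L\log L$ be the Orlicz space with $M(t)=t\log(e+t).$ Extending the work of Solomyak \cite{Sol94,Sol95} in even dimensions, Sukochev and Zanin \cite[Theorems 1.1 and 1.3]{SZ} proved that, for every $d,$
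\begin{align}
\|T_f\|_{1,\infty}&\leq c_d\|f\|_{L_M(\T^d)},&&X=\T^d,\label{sz torus}\\
\|T_f\|_{1,\infty}&\leq c_d\Big(\|f\|_{L_M(\R^d)}+\int_{\R^d}|f(x)|\log(1+|x|)dx\Big),&&X=\R^d.\label{sz space}
\end{align}
Estimates of this type are now available for $L\log L$ densities with respect to Ahlfors regular measures \cite{KS,RSh,Roz}, for matrix-valued potentials \cite{Ponge}, and on quantum tori \cite{LZ}. The last paper also gives a simpler proof of \eqref{sz torus}. All these results provide sufficient conditions. We give a condition which is both necessary and sufficient.

Let $\nu$ be a positive Radon measure on $X.$ The operator $T_\nu$ is defined by means of the form $\int|u|^2d\nu$ (see Subsection \ref{operator subsection}), and a function $f\geq0$ is identified with the measure $f\,dx.$ Consider the dyadic cubes $2^{-j}(z+[0,1)^d),$ $j\geq0,$ $z\in\Z^d,$ in $X.$ We say that a cube $Q$ has {\it level} $k\in\Z$ if
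$$2^k<\nu(Q)\leq2^{k+1}.$$
A {\it chain} is a maximal family of nested cubes of the same level. Each cube of positive measure belongs to exactly one chain. We write $|\Gamma|$ for the number of cubes in a chain $\Gamma$ and set
\begin{equation}\label{a def}
a_\Gamma(\nu)=\sum_{Q\in\Gamma}\nu(Q),\qquad a(\nu)=\big(a_\Gamma(\nu)\big)_\Gamma.
\end{equation}

\begin{thm}\label{main thm} Let $d\in\mathbb{N}$ and let $X$ be $\T^d$ or $\R^d.$ For every positive Radon measure $\nu$ on $X,$ we have
$$c_d^{-1}\|a(\nu)\|_{1,\infty}\leq\|T_\nu\|_{1,\infty}\leq c_d\|a(\nu)\|_{1,\infty}.$$
In particular, $T_\nu\in\cL_{1,\infty}$ if and only if $a(\nu)\in l_{1,\infty}.$ The same holds, with constants $c_{d,p,q},$ for the Lorentz quasi-norms $\|\cdot\|_{p,q},$ $1\leq p<\infty,$ $0<q\leq\infty.$
\end{thm}

For complex-valued $f,$ it follows that $\|T_f\|_{1,\infty}\leq c_d\|a(|f|)\|_{1,\infty}.$ We claim no converse when $f$ changes sign. In Section \ref{orlicz section}, we show that this bound implies \eqref{sz torus} and \eqref{sz space}. It is strictly stronger. For example, if $d\geq2$ and $0\leq f\in L_1(\T^d)$ is independent of one of the variables, then every chain is a single cube and $\|a(f)\|_{1,\infty}\leq4\|f\|_1.$

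The lower bound also explains why no symmetric norm controls $\|T_f\|_{1,\infty}$ on $\R^d$ \cite[Theorem 1.2]{SZ}. If $f$ is the indicator of $2^{nd}$ integer translates of $[0,2^{-n})^d,$ then $f$ is supported on a set of measure $1,$ while $\|a(f)\|_{1,\infty}\geq n+1.$ On the torus, $L_M$ is known to be optimal among Orlicz spaces \cite{SZopt}. That result is obtained from the uniform norm of $T_f,$ which remains finite on a larger Marcinkiewicz space. Theorem \ref{main thm} allows us to treat all symmetric spaces.

\begin{thm}\label{symmetric thm} Let $E$ be a symmetric quasi-Banach function space on $\T^d$ such that $\|T_f\|_{1,\infty}\leq\|f\|_E$ for all $0\leq f\in E.$ Then $E\subset L_M(\T^d)$ and $\|f\|_{L_M}\leq c_d\|f\|_E$ for all $f\in E.$
\end{thm}

Our third result concerns the Weyl asymptotics
\begin{equation}\label{weyl}
\lim_{n\to\infty}n\mu(n,T_f)=\kappa_d\int_Xf,\qquad\kappa_d=(2\pi)^{-d}{\rm Vol}(\mathbb{B}^d),
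\end{equation}
where $\mathbb{B}^d$ is the unit ball. On compact manifolds, this formula is known for $0\leq f\in L_M$ \cite{Roz,SZconnes,Ponge}. Its validity turns out to depend only on the long chains. Set
$$\rho_L(f)=\big\|(a_\Gamma(f))_{|\Gamma|\geq L}\big\|_{1,\infty},\qquad f_N=f\chi_{\{f\leq N,\ |x|\leq N\}},$$
where the restriction $|x|\leq N$ is dropped on the torus.

\begin{thm}\label{weyl thm} Let $X$ be $\T^d$ or $\R^d$ and let $0\leq f\in L_1(X).$ The following conditions are equivalent.
\begin{enumerate}[{\rm (i)}]
\item\label{wa} $T_f$ is compact and \eqref{weyl} holds;
\item\label{wb} $\rho_L(f)\to0$ as $L\to\infty;$
\item\label{wc} $\|T_{f-f_N}\|_{1,\infty}\to0$ as $N\to\infty.$
\end{enumerate}
\end{thm}

We now return to Schr\"odinger operators. For $0\leq f\in L_1^{\rm loc}(\R^d),$ let $N_-(f)$ be the supremum of the dimensions of the subspaces of $C_c^\infty(\R^d)$ on which the form $\|(-\Delta)^{\frac d4}u\|_2^2-\int f|u|^2$ is negative definite. This is the variational definition of the number of negative eigenvalues of $(-\Delta)^{\frac d2}-M_f.$

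For $d=2,$ Birman and Laptev \cite{BL} showed that $N_-(\alpha f)$ may grow faster than $\alpha$ for integrable $f,$ and may grow linearly without obeying the Weyl formula. Sufficient conditions for linear growth are given in \cite{Sol94,LS13,GN,Shar}, and a necessary one in \cite{Shar}. Laptev and Solomyak \cite{LS12} found criteria for linear growth and for the Weyl formula when $f$ is radial. The problem for general potentials is recorded as open by Frank and Laptev \cite{FL}.

To solve it, we add the ``cubes centred at infinity''
$$\Omega_i=\R^d\backslash[-2^i,2^i)^d,\quad i\geq0,$$
to our family of cubes. We also add all dyadic cubes with side greater than $1$ which do not have $0$ as a vertex. For $0\leq f\in L_1(\R^d),$ let $\dot a(f)$ and $\dot\rho_L(f)$ be defined as $a(f)$ and $\rho_L(f),$ using the chains of this larger family.

\begin{thm}\label{schrodinger thm} Let $d\in\mathbb{N},$ $1\leq p<\infty$ and $0\leq f\in L_1^{\rm loc}(\R^d).$
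\begin{enumerate}[{\rm (i)}]
\item\label{sa} $N_-(\alpha f)=O(\alpha^p)$ as $\alpha\to\infty$ if and only if $f\in L_1(\R^d)$ and $\dot a(f)\in l_{p,\infty}.$ In this case,
$$N_-(\alpha f)\leq1+c_{d,p}\alpha^p\|\dot a(f)\|_{p,\infty}^p,\quad\alpha>0.$$
\item\label{sb} Let $f\in L_1(\R^d).$ Then $\alpha^{-1}N_-(\alpha f)\to\kappa_d\int f$ as $\alpha\to\infty$ if and only if $\dot\rho_L(f)\to0$ as $L\to\infty.$
\end{enumerate}
\end{thm}

As far as we know, Theorems \ref{main thm}--\ref{schrodinger thm} are new in every dimension. For upper and lower bounds with measure potentials away from the critical order, see \cite{NR}.

\subsection{Strategy of the proof}

In Section \ref{tree section}, we compare the embedding of $W^{\frac d2,2}$ into $L_2(\nu)$ with the Hardy operator $(g_Q)\mapsto\sum_Qg_Q\chi_Q$ on the tree of cubes. Such tree models are familiar from the theory of Carleson measures \cite{ARS}. Singular values of Hardy operators on trees were estimated by Naimark and Solomyak \cite{NS} and by Evans, Harris and Lang \cite{EHL}. The main point of the present argument is to cut the tree according to the value of $\nu(Q).$ The resulting pieces never branch, so each of them carries a one-dimensional problem. In this sense, $a(\nu)$ is a counterpart of the sequence used for radial potentials in \cite{BL,LS12}.

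For the upper estimate, we majorise $a(\nu)$ by a maximal sequence, in the manner of Rochberg and Semmes \cite{RS}. The chains on which this sequence is small are handled all at once by the Carleson embedding theorem. The remaining chains are cut into blocks, and a polynomial is removed on each block, as in the piecewise polynomial approximation of Birman and Solomyak \cite{BS67}. Counting the blocks produces a sum of square roots, as in the one-dimensional bounds used in \cite{GN,Shar}. Neither the Trudinger inequality nor a covering lemma is needed.

For the lower estimate, we attach a logarithmic test function to each chain and select a fixed proportion of the chains which live on disjoint annuli. This is a dyadic relative of the method of Grigor'yan, Netrusov and Yau \cite{GNY}.

Theorems \ref{symmetric thm}, \ref{weyl thm} and \ref{schrodinger thm} are derived from the two-sided estimate in Sections \ref{orlicz section}, \ref{weyl section} and \ref{schrodinger section}.

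\section{Preliminaries}

The symbols $c_d,$ $c_{d,p,q},$ etc.\ denote positive constants, not necessarily the same at each occurrence, which are determined by their subscripts.

\subsection{Sequence spaces and trace ideals}

We write $\mu(x)$ for the decreasing rearrangement of a sequence or a function $x.$ For a bounded operator $T,$ we set $\mu(n,T)=\inf\{\|T-R\|_\infty:{\rm rank}(R)\leq n\},$ $n\geq0.$ If $x$ is a sequence or an operator, let
$$n(t,x)=\#\{n\geq0:\mu(n,x)>t\},\qquad\|x\|_{p,q}=\big\|t\,n(t,x)^{\frac1p}\big\|_{L_q(\R_+,\frac{dt}t)}.$$
These quasi-norms define the Lorentz spaces $l_{p,q}$ and the ideals $\cL_{p,q}.$ Note that $\|x\|_{p,\infty}=\sup_n(n+1)^{\frac1p}\mu(n,x).$

By the Aoki-Rolewicz theorem, in $l_{p,q}$ and in $L_r,$ $0<r\leq\infty,$ we have
\begin{equation}\label{geometric}
\Big\|\sum_{i\geq0}x_i\Big\|\leq c\sup_{i\geq0}2^{\delta i}\|x_i\|,\quad\delta>0,
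\end{equation}
where $c$ depends on $\delta$ and on the exponents. The inequality $\mu(n_1+n_2,A+B)\leq\mu(n_1,A)+\mu(n_2,B)$ implies that, for $0<\epsilon<1,$
\begin{equation}\label{ky fan}
\limsup_{n\to\infty}n\mu(n,A+B)\leq\frac1{1-\epsilon}\limsup_{n\to\infty}n\mu(n,A)+\frac1\epsilon\limsup_{n\to\infty}n\mu(n,B).
\end{equation}
The same is true with the first two upper limits replaced by lower limits.

\subsection{Sobolev spaces and the operator $T_\nu$}\label{operator subsection}

We treat three cases simultaneously: toric, Euclidean and homogeneous. In each of them, we specify a Hilbert norm on $C_c^\infty(X)$ and a family of sets called {\it cells}. The completion of $C_c^\infty(X)$ is denoted by $\cH.$
\begin{itemize}
\item[(T)] $X=\T^d$ and $\|u\|_{\cH}=\|(1-\Delta)^{\frac d4}u\|_2.$ The cells are the dyadic cubes in $[0,1)^d.$
\item[(E)] $X=\R^d$ and $\|u\|_{\cH}=\|(1-\Delta)^{\frac d4}u\|_2.$ The cells are the dyadic cubes with side at most $1.$
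\item[(H)] $X=\R^d$ and $\|u\|_{\cH}^2=\|(-\Delta)^{\frac d4}u\|_2^2+|\lambda(u)|^2,$ where $\lambda(u)=\int_{[-\frac12,\frac12]^d}u.$ The cells are the sets $\Omega_i,$ $i\geq0,$ and all dyadic cubes except those with side greater than $1$ and a vertex at $0.$
\end{itemize}
Unless a case is named, every statement below refers to all three.

Let $\nu$ be a positive Borel measure which is finite on every cell. In case (H), this means that $\nu$ is finite. If the identity map from $C_c^\infty(X)$ to $L_2(\nu)$ extends to a bounded operator $J_\nu:\cH\to L_2(\nu),$ we set $T_\nu=J_\nu^\ast J_\nu.$ Otherwise, all quasi-norms of $T_\nu$ are declared infinite. In cases (T) and (E), the unitary operator $(1-\Delta)^{-\frac d4}:L_2(X)\to\cH$ identifies $T_f$ with the operator in the introduction. The map $\nu\mapsto T_\nu$ is additive and monotone.

Let $n_\nu(t)$ be the supremum of the dimensions of the subspaces of $C_c^\infty(X)$ on which $\int|u|^2d\nu>t\|u\|_{\cH}^2$ for $u\neq0.$ If $J_\nu$ is bounded, then $n_\nu(t)=n(t,T_\nu)$ by the minimax principle.

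\subsection{Cells and chains}

Two cells are either nested or disjoint, and each cell lies in only finitely many others. Each cell is the disjoint union of at least $2$ and at most $4^d$ maximal smaller cells, called its children. The children of $\Omega_i$ are $\Omega_{i+1}$ and $4^d-2^d$ cubes with side $2^i.$ Sums over $Q$ run over cells, unless stated otherwise.

Levels, chains, the numbers $a_\Gamma=a_\Gamma(\nu)$ and the quantities $\rho_L$ are defined as in the introduction, with cells in place of cubes. Thus, in case (H), we omit the dots over $a$ and $\rho_L.$ The level of a chain $\Gamma$ is denoted by $k_\Gamma.$ Its largest cell is denoted by $R_\Gamma$ and is called its top.

\begin{fact}\label{chain fact} The chains have the following properties.
\begin{enumerate}[{\rm (i)}]
\item\label{ca} They partition the family of cells of positive measure. Nested cells of equal level belong to the same chain. Each cell of a chain, other than the top, is a child of another cell of that chain.
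\item\label{cb} Distinct chains of equal level have disjoint tops.
\item\label{cc} If some cell of $\Gamma'$ lies in $R_\Gamma,$ then $R_{\Gamma'}\subset R_\Gamma.$
\item\label{cd} $\|(2^{k_\Gamma})_\Gamma\|_{1,\infty}\leq2\nu(X).$
\end{enumerate}
\end{fact}
\begin{proof} Every cell of level $k$ lies in a unique maximal cell $R$ of level $k.$ The cell $R$ cannot contain two disjoint cells of level $k,$ since their total measure would exceed $2^{k+1}.$ Hence, the cells of level $k$ in $R$ form a chain. Also, a cell lying between two cells of level $k$ has level $k.$ This proves \eqref{ca} and \eqref{cb}. If \eqref{cc} failed, then $R_\Gamma$ would belong to $\Gamma'$ without being its top, which contradicts \eqref{ca}. By \eqref{cb}, there are at most $2^{-k}\nu(X)$ chains of level $k.$ Summing over $2^k>t,$ we obtain \eqref{cd}.
\end{proof}

The next assertion is the dyadic Carleson embedding theorem in its dual form.

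\begin{fact}\label{carleson fact} Let $\cF$ be a family of cells such that $\sum_{Q\subset R}\nu(Q)^2\leq t\nu(R)$ for every $R\in\cF.$ For all $g_Q\geq0,$ we have
$$\int\Big(\sum_{Q\in\cF}g_Q\chi_Q\Big)^2d\nu\leq4t\sum_{Q\in\cF}g_Q^2.$$
\end{fact}
\begin{proof} We may discard the cells of measure $0.$ Let $0\leq\varphi\in L_2(\nu),$ let $\varphi_Q$ be its $\nu$-average over $Q$ and let $\varphi^\ast=\sup_Q\varphi_Q\chi_Q.$ Applying the hypothesis to the maximal cells $R\in\cF$ with $\varphi_R>s,$ we get
$$\sum_{Q\in\cF,\ \varphi_Q>s}\nu(Q)^2\leq t\nu(\{\varphi^\ast>s\}),\quad s>0.$$
Integration against $2s\,ds$ and Doob's maximal inequality give $\sum_{Q\in\cF}(\int_Q\varphi\,d\nu)^2\leq4t\int\varphi^2d\nu.$ The assertion is dual to this inequality.
\end{proof}

\section{Critical Sobolev space and the tree of cells}\label{tree section}

The two lemmas in this section do not involve $\nu.$ They contain everything that the proof of Theorem \ref{main thm} uses about $\cH.$

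\begin{lem}\label{majorant lemma} There are linear subspaces $Z_R\subset C_c^\infty(X)$ of codimension at most $c_d,$ indexed by the cells, with the following property. For every $u\in C_c^\infty(X),$ there exist numbers $g_Q\geq0$ such that $\sum_Qg_Q^2\leq c_d\|u\|_{\cH}^2$ and
\begin{align}
|u|&\leq\sum_Qg_Q\chi_Q&&\mbox{on }X,\label{global majorant}\\
|u|&\leq\sum_{Q\subset R}g_Q\chi_Q&&\mbox{on every cell }R\mbox{ such that }u\in Z_R.\label{local majorant}
\end{align}
\end{lem}
\begin{proof} Let $|\nabla|=(-\Delta)^{\frac12}$ and $u_j=\chi_{[2^j,2^{j+1})}(|\nabla|)u,$ $j\in\Z.$ In cases (T) and (E), we instead take $u_0=\chi_{[0,2)}(|\nabla|)u$ and $u_j=0$ for $j<0.$ The series $\sum_ju_j$ converges to $u$ uniformly, together with all derivatives. The numbers $\epsilon_j=2^{\frac{jd}2}\|u_j\|_2$ satisfy $\sum_j\epsilon_j^2\leq\|u\|_{\cH}^2.$ Below, $C$ is a sufficiently large constant depending only on $d.$

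{\bf Step 1: cubes.} For every dyadic cube $Q$ with side $2^{-j}$ (not necessarily a cell), set
$$h_Q=\max_{|\gamma|\leq d}2^{-j|\gamma|}\sup_Q|\partial^\gamma u_j|.$$
The embedding $W^{d,2}((0,1)^d)\subset C([0,1]^d)$ yields, after scaling,
$$h_Q^2\leq c_d2^{jd}\sum_{|\gamma|\leq2d}2^{-2j|\gamma|}\int_Q|\partial^\gamma u_j|^2.$$
Since $\|\partial^\gamma u_j\|_2\leq2^{(j+1)|\gamma|}\|u_j\|_2,$ the sum of $h_Q^2$ over the cubes with side $2^{-j}$ is at most $c_d\epsilon_j^2.$ Thus, $\|h\|_{l_2}\leq c_d\|u\|_{\cH}.$

Let $Q^{(i)}\supset Q$ be the dyadic cube whose side is $2^i$ times that of $Q.$ For every cell $Q$ which is a cube, set
$$g_Q=C\sum_{i\geq0}2^{-id}h_{Q^{(i)}}.$$
In cases (T) and (E), the cubes with side greater than $1$ are omitted from this sum. For fixed $i,$ a given cube equals $Q^{(i)}$ for at most $2^{id}$ cubes $Q.$ Therefore,
$$\|g\|_{l_2}\leq C\sum_{i\geq0}2^{-\frac{id}2}\|h\|_{l_2}\leq c_d\|u\|_{\cH}.$$

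Let the cell $R$ be a cube with side $2^{-j}$ and let $v=\sum_{i\geq1}u_{j-i}.$ Define $Z_R$ by the requirement that all derivatives of $v$ of orders $0,\dots,d-1$ vanish at the centre of $R.$ These are at most $c_d$ linear conditions on $u.$ If $u\in Z_R,$ then Taylor's formula gives
$$\sup_R|v|\leq c_d2^{-jd}\max_{|\gamma|=d}\sup_R|\partial^\gamma v|\leq c_d\sum_{i\geq1}2^{-id}h_{R^{(i)}}.$$
All dyadic subcubes of $R$ are cells, and $|u-v|\leq\sum_{Q\subset R}h_Q\chi_Q$ on $R.$ This proves \eqref{local majorant} for cubes. In cases (T) and (E), we have $v=0$ for every unit cube $R,$ so \eqref{global majorant} follows and the proof is finished.

{\bf Step 2: the cells $\Omega_i$ in case (H).} For $l\geq0,$ set
$$v_l=\sum_{j<-l}u_j,\qquad g_{\Omega_l}=C\sum_{j\leq-l}2^{j+l}\epsilon_j.$$
By Young's convolution inequality, $\sum_lg_{\Omega_l}^2\leq c_d\|u\|_{\cH}^2.$ The Cauchy-Schwarz inequality on the Fourier side gives $\|u_j\|_\infty+2^{-j}\|\nabla u_j\|_\infty\leq c_d\epsilon_j.$ Hence,
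\begin{equation}\label{low frequency}
|u_{-l}(0)|\leq\frac12g_{\Omega_l},\qquad|v_l(x)-v_l(0)|\leq\frac12g_{\Omega_l},\quad x\notin\Omega_{l+1}.
\end{equation}
Let $x\in\Omega_i$ and choose $l\geq i$ with $x\in\Omega_l\backslash\Omega_{l+1}.$ We have
$$u(x)-v_i(0)=\sum_{j\geq-l}u_j(x)+\big(v_l(x)-v_l(0)\big)-\sum_{r=i+1}^lu_{-r}(0).$$
The dyadic cubes with side at most $2^l$ which contain $x$ are cells lying in $\Omega_i.$ Using \eqref{low frequency}, we conclude that
\begin{equation}\label{omega majorant}
|u-v_i(0)|\leq\sum_{Q\subset\Omega_i}g_Q\chi_Q\quad\mbox{on }\Omega_i.
\end{equation}
So, \eqref{local majorant} holds with $Z_{\Omega_i}=\{u:v_i(0)=0\}.$

Finally, $|v_0-v_0(0)|\leq c_d\|u\|_{\cH}$ on $[-1,1)^d$ by \eqref{low frequency}, and $\|u-v_0\|_2\leq\|u\|_{\cH}.$ Thus,
$$|v_0(0)|\leq|\lambda(u)|+|\lambda(u-v_0)|+|\lambda(v_0-v_0(0))|\leq c_d\|u\|_{\cH}.$$
Add $C\|u\|_{\cH}$ to $g_Q$ for each of the $2^d+1$ maximal cells $Q.$ Then \eqref{global majorant} holds on $\Omega_0$ by \eqref{omega majorant}. It holds on $[-1,1)^d$ because $|u-v_0|\leq\sum_Qh_Q\chi_Q$ and $|v_0|\leq c_d\|u\|_{\cH}$ there.
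\end{proof}

The second lemma goes in the opposite direction.

\begin{lem}\label{bump lemma} Let $\cF$ be a finite family of cells and let $Y\subset X$ be bounded. There exist real-valued functions $\phi_Q\in C_c^\infty(X),$ $Q\in\cF,$ such that $\phi_Q\geq1$ on $Q\cap Y$ and
$$\Big\|\sum_{Q\in\cF}s_Q\phi_Q\Big\|_{\cH}^2\leq c_d\sum_{Q\in\cF}|s_Q|^2,\quad s_Q\in\mathbb{C}.$$
\end{lem}
\begin{proof} Let $D=(1-\Delta)^{\frac12}$ in cases (T) and (E), and let $D=|\nabla|$ in case (H). Suppose that finitely many functions $y_j$ satisfy
\begin{equation}\label{scale bounds}
\|y_j\|_2\leq c_d2^{-\frac{jd}2}\beta_j,\qquad\|D^dy_j\|_2\leq c_d2^{\frac{jd}2}\beta_j.
\end{equation}
For $i\leq j,$ we have $|\langle D^{\frac d2}y_i,D^{\frac d2}y_j\rangle|=|\langle D^dy_i,y_j\rangle|\leq c_d2^{-\frac{(j-i)d}2}\beta_i\beta_j.$ Consequently,
\begin{equation}\label{almost orthogonality}
\Big\|D^{\frac d2}\sum_jy_j\Big\|_2^2\leq c_d\sum_j\beta_j^2.
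\end{equation}

Fix $0\leq\phi\in C_c^\infty((-\frac14,\frac54)^d)$ with $\phi=1$ on $[0,1]^d.$ For a cube $Q=2^{-j}(z+[0,1)^d),$ let $\phi_Q(x)=\phi(2^jx-z),$ periodised in case (T). For fixed $j,$ the supports have bounded overlap. Hence, the sum $y_j$ of $s_Q\phi_Q$ over the cubes $Q\in\cF$ with side $2^{-j}$ satisfies \eqref{scale bounds}, where $\beta_j^2$ is the sum of the corresponding $|s_Q|^2.$ By \eqref{almost orthogonality}, this settles cases (T) and (E).

In case (H), a cell which is a cube with side $2^l>1$ does not meet $(-2^l,2^l)^d.$ So, $\lambda(y_j)=0$ for $j<0,$ while $|\lambda(y_j)|\leq c_d2^{-\frac{jd}2}\beta_j$ for $j\geq0.$ This gives the required bound for the sum over the cubes in $\cF.$

It remains to treat the cells $\Omega_i.$ Fix a real $\psi\in C_c^\infty((-1,1)^d)$ with $\psi=1$ on $[-\frac12,\frac12]^d.$ Set
$$\psi_i(x)=\psi(2^{-i}x),\qquad\eta_N=\frac1N\sum_{i=N+1}^{2N}\psi_i.$$
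Applying \eqref{almost orthogonality} to $y_{-i}=s_i\psi_i,$ we get $\|D^{\frac d2}\sum_is_i\psi_i\|_2^2\leq c_d\sum_i|s_i|^2.$ In particular,
\begin{equation}\label{eta}
\|D^{\frac d2}\eta_N\|_2^2\leq\frac{c_d}N,\qquad\eta_N=1\mbox{ on }[-2^N,2^N]^d.
\end{equation}
Choose $N\geq|\cF|$ with $Y\subset[-2^N,2^N]^d$ and let $\phi_{\Omega_i}=\eta_N-\psi_i.$ Then $\phi_{\Omega_i}=1$ on $\Omega_i\cap Y$ and $\lambda(\phi_{\Omega_i})=0.$ Summing over the indices $i$ with $\Omega_i\in\cF,$ we obtain
$$\Big\|\sum_is_i\phi_{\Omega_i}\Big\|_{\cH}^2\leq\frac{c_d}N\Big|\sum_is_i\Big|^2+c_d\sum_i|s_i|^2\leq2c_d\sum_i|s_i|^2.$$
\end{proof}

\section{Proof of Theorem \ref{main thm}}

We prove the theorem in all three cases (T), (E) and (H).

\subsection{Estimate from above}

For every chain $\Gamma,$ set
$$b_\Gamma=2^{-k_\Gamma}\sum_{Q\subset R_\Gamma}\nu(Q)^2.$$
Keeping only the cells $Q\in\Gamma,$ we see that $b_\Gamma\geq a_\Gamma.$ At the level of quasi-norms, the converse also holds.

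\begin{lem}\label{maximal lemma} For $1\leq p<\infty$ and $0<q\leq\infty,$ we have $\|b\|_{p,q}\leq c_{p,q}\|a\|_{p,q}.$
\end{lem}
\begin{proof} For $i\geq0,$ let $\mathcal{C}_i(\Gamma)$ be the set of chains $\Gamma'$ of level $k_\Gamma-i$ with $R_{\Gamma'}\subset R_\Gamma.$ Define a linear operator on sequences indexed by the chains by
$$(\Lambda_ix)_\Gamma=2^{-i}\sum_{\Gamma'\in\mathcal{C}_i(\Gamma)}x_{\Gamma'}.$$
We have $\sum_{Q\in\Gamma'}\nu(Q)^2\leq2^{k_{\Gamma'}+1}a_{\Gamma'}.$ By Scholium \ref{chain fact} \eqref{cc}, it follows that $b\leq2\sum_{i\geq0}\Lambda_ia.$

By Scholium \ref{chain fact} \eqref{cb}, the set $\mathcal{C}_i(\Gamma)$ has at most $2^{i+1}$ elements and, for fixed $i,$ these sets are pairwise disjoint. The first property gives $\|\Lambda_i\|_{l_\infty\to l_\infty}\leq2.$ The second one gives $\|\Lambda_i\|_{l_{1/2}\to l_{1/2}}\leq2^{-i}.$ Since $l_{p,q}$ is the real interpolation space $(l_{1/2},l_\infty)_{1-\frac1{2p},q}$ (see \cite[Chapter 5]{BeLo}), we obtain
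$$\|\Lambda_ia\|_{p,q}\leq c_{p,q}2^{-\frac i{2p}}\|a\|_{p,q}.$$
It remains to apply \eqref{geometric}.
\end{proof}

\begin{prop}\label{upper prop} If the sequence $b$ is bounded, then $J_\nu$ is bounded and
$$n(c_dt,T_\nu)\leq c_d\sum_{\Gamma:\ b_\Gamma>t}\Big(\frac{b_\Gamma}t\Big)^{\frac12},\quad t>0.$$
\end{prop}
\begin{proof} Fix $t$ such that the sum on the right, which we denote by $\Sigma,$ is finite. We construct a subspace $Z\subset C_c^\infty(X)$ of codimension at most $c_d\Sigma$ such that
\begin{equation}\label{upper goal}
\int|u|^2d\nu\leq c_dt\|u\|_{\cH}^2,\quad u\in Z.
\end{equation}
For $t>\sup b,$ we have $\Sigma=0,$ so \eqref{upper goal} shows that $J_\nu$ is bounded. The required estimate then follows from \eqref{upper goal} by the minimax principle.

Call a chain {\it heavy} if $b_\Gamma>t,$ and call its cells heavy as well. There are finitely many heavy chains. Each of them is finite, since $a_\Gamma\leq b_\Gamma<\infty.$ All other cells are {\it light}. If a light cell $R$ belongs to a chain $\Gamma,$ then
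\begin{equation}\label{light}
\sum_{Q\subset R}\nu(Q)^2\leq2^{k_\Gamma}b_\Gamma\leq t\nu(R).
\end{equation}
The remaining light cells have measure $0.$ Thus, the light cells satisfy the hypothesis of Scholium \ref{carleson fact}, and each of them has measure at most $t.$

For a heavy cell $Q,$ let $S_Q$ be the set of points for which $Q$ is the smallest heavy cell containing them. These sets are pairwise disjoint. The set $S_Q$ is covered by the light children of $Q,$ so $\nu(S_Q)\leq4^dt.$

For a set $B$ of consecutive cells of a heavy chain, write $S_B=\bigcup_{Q\in B}S_Q.$ We say that $B$ is admissible if
\begin{equation}\label{admissible}
|B|\cdot\nu(S_B)\leq4^dt.
\end{equation}
A single cell is admissible. Starting from the top, cut each heavy chain $\Gamma$ into admissible blocks $B_1,\dots,B_r,$ taking each block as long as possible. None of the unions $B_{2i-1}\cup B_{2i}$ is admissible. By the Cauchy-Schwarz inequality,
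$$\Big\lfloor\frac r2\Big\rfloor(4^dt)^{\frac12}\leq\sum_{1\leq i\leq r/2}\Big(|B_{2i-1}\cup B_{2i}|\cdot\nu(S_{B_{2i-1}\cup B_{2i}})\Big)^{\frac12}\leq\big(|\Gamma|\nu(R_\Gamma)\big)^{\frac12}\leq(2b_\Gamma)^{\frac12}.$$
Hence, $r\leq3(b_\Gamma/t)^{\frac12},$ and the total number of blocks is at most $3\Sigma.$

Let $Z$ be the intersection of the subspaces $Z_R$ from Lemma \ref{majorant lemma}, where $R$ runs over the largest cells of the blocks. Its codimension is at most $c_d\Sigma.$ Let $u\in Z$ and let $(g_Q)$ be as in that lemma. We claim that
\begin{equation}\label{split}
|u|\leq\sum_{Q\ {\rm light}}g_Q\chi_Q+\sum_B\Big(\sum_{Q\in B}g_Q\Big)\chi_{S_B},
\end{equation}
where $B$ runs over the blocks. At a point which lies in no heavy cell, this is \eqref{global majorant}. Otherwise, the point belongs to $S_{Q_0}$ for a cell $Q_0$ of some block $B.$ Apply \eqref{local majorant} to the largest cell $R$ of $B.$ A cell $Q\subset R$ containing the point either lies between $Q_0$ and $R,$ and then belongs to $B,$ or is smaller than $Q_0,$ and then is light. This proves \eqref{split}.

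We estimate the first sum in \eqref{split} by Scholium \ref{carleson fact}. The sets $S_B$ are disjoint, so the square of the $L_2(\nu)$-norm of the second sum is at most
$$\sum_B\nu(S_B)|B|\sum_{Q\in B}g_Q^2\leq4^dt\sum_Qg_Q^2.$$
Since $\sum_Qg_Q^2\leq c_d\|u\|_{\cH}^2,$ we arrive at \eqref{upper goal}.
\end{proof}

\subsection{Estimate from below}

Let $w=1$ on $\T^d$ and $w(x)=(1+|x|)^{-2d}$ on $\R^d.$ The last assertion of the following lemma is needed only in Section \ref{orlicz section}.

\begin{lem}\label{selection lemma} Let $\cF$ be a finite family of finite chains. There exist $\cG\subset\cF$ with $|\cG|\geq\frac14|\cF|$ and pairwise disjoint bounded Borel sets $E_\Gamma,$ $\Gamma\in\cG,$ such that
\begin{enumerate}[{\rm (i)}]
\item\label{sela} $E_\Gamma$ lies in every cell of $\Gamma;$
\item\label{selb} $a_\Gamma\leq4|\Gamma|\nu(E_\Gamma);$
\item\label{selc} $\sum_{\Gamma\in\cG}e^{\delta|\Gamma|}\int_{E_\Gamma}w\leq c_d,$ where $\delta>0$ depends only on $d.$
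\end{enumerate}
\end{lem}
\begin{proof} Keep at least half of the chains so that all their levels have the same parity. Their tops are distinct and form a finite forest under inclusion. A forest has no more edges than vertices, so at least half of its vertices have at most one immediate successor. Let $\cG$ consist of the corresponding chains.

For $\Gamma\in\cG,$ let $R_\Gamma'\subsetneq R_\Gamma$ be this successor, or the empty set if there is none. Every top in the forest which is strictly contained in $R_\Gamma$ lies in $R_\Gamma'.$ Hence, the sets $R_\Gamma\backslash R_\Gamma',$ $\Gamma\in\cG,$ are pairwise disjoint. By Scholium \ref{chain fact} \eqref{cb} and the parity condition, the level of a nonempty $R_\Gamma'$ is at most $k_\Gamma-2.$ So, $\nu(R_\Gamma')\leq2^{k_\Gamma-1}.$

If $Q_\Gamma$ is the smallest cell of $\Gamma,$ then $\nu(Q_\Gamma\backslash R_\Gamma')>2^{k_\Gamma-1}.$ Take a bounded Borel set $E_\Gamma\subset Q_\Gamma\backslash R_\Gamma'$ with $\nu(E_\Gamma)>2^{k_\Gamma-1}.$ Since $a_\Gamma\leq2^{k_\Gamma+1}|\Gamma|,$ we obtain \eqref{sela} and \eqref{selb}.

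Consider the finite measure $dm=w\,dx.$ On every cell which is a cube, $w$ varies by at most a factor $c_d.$ The $m$-measures of $\Omega_i$ and of each of its children are comparable to $2^{-id}.$ Hence, each child carries at least a fixed fraction of the $m$-measure of its parent. As there are at least two children, it carries at most a fraction $e^{-\delta},$ with $\delta=\delta_d>0.$ Therefore,
$$m(E_\Gamma)\leq e^{-\delta(|\Gamma|-1)}m(R_\Gamma),\qquad m(R_\Gamma)\leq(1-e^{-\delta})^{-1}m(R_\Gamma\backslash R_\Gamma').$$
Summation over $\Gamma\in\cG$ gives \eqref{selc}.
\end{proof}

\begin{prop}\label{lower prop} If $J_\nu$ is bounded, then
$$\mu(n,a)^{\frac12}\leq\frac{c_d}{n+1}\sum_{k=0}^n\mu(k,T_\nu)^{\frac12},\quad n\geq0.$$
\end{prop}
\begin{proof} First, every chain $\Gamma$ is finite. Indeed, let $Q_1\supset\dots\supset Q_l$ be cells of $\Gamma$ and choose a bounded set $Y$ with $\nu(Q_l\cap Y)>2^{k_\Gamma}.$ Testing $J_\nu$ on the function $\sum_i\phi_{Q_i}$ from Lemma \ref{bump lemma}, we get $l^22^{k_\Gamma}\leq c_dl\|J_\nu\|_\infty^2,$ which bounds $l.$

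Let $0<t<\mu(n,a).$ Take $n+1$ chains with $a_\Gamma>t$ and apply Lemma \ref{selection lemma} to them. Then apply Lemma \ref{bump lemma} to all the cells of the chains in $\cG,$ with $Y=\bigcup_\Gamma E_\Gamma.$ For $\Gamma\in\cG,$ set
$$\xi_\Gamma=|\Gamma|^{-\frac12}\sum_{Q\in\Gamma}\phi_Q,\qquad e_\Gamma=\nu(E_\Gamma)^{-\frac12}\chi_{E_\Gamma}.$$
Let $U:l_2(\cG)\to\cH$ and $V:l_2(\cG)\to L_2(\nu)$ map the standard basis to $(\xi_\Gamma)$ and to $(e_\Gamma),$ respectively. Distinct chains have no common cell, so $\|U\|_\infty\leq c_d.$ The operator $V$ is an isometry. Moreover,
$$\langle J_\nu\xi_\Gamma,e_\Gamma\rangle\geq\big(|\Gamma|\nu(E_\Gamma)\big)^{\frac12}\geq\frac12t^{\frac12}.$$
Since $\frac14(n+1)\leq|\cG|\leq n+1,$ it follows that
$$\frac{n+1}8t^{\frac12}\leq{\rm Tr}(V^\ast J_\nu U)\leq\sum_{k=0}^n\mu(k,V^\ast J_\nu U)\leq c_d\sum_{k=0}^n\mu(k,J_\nu).$$
Finally, $\mu(k,J_\nu)=\mu(k,T_\nu)^{\frac12}.$
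\end{proof}

\begin{proof}[Proof of Theorem \ref{main thm}] By Hardy's inequality, the Ces\`aro operator is bounded on $l_{2p,2q},$ because $2p>1.$ Hence, Proposition \ref{lower prop} gives $\|a\|_{p,q}\leq c_{d,p,q}\|T_\nu\|_{p,q}.$

Conversely, let $a\in l_{p,q}.$ Then $b\in l_{p,q}$ by Lemma \ref{maximal lemma}. In Proposition \ref{upper prop}, group together the chains with $2^it<b_\Gamma\leq2^{i+1}t.$ This yields
$$t^pn(c_dt,T_\nu)\leq c_d\sum_{i\geq0}2^{\frac{i+1}2}t^pn(2^it,b).$$
The quasi-norm of the $i$-th summand in $L_{q/p}(\R_+,\frac{dt}t)$ equals $2^{\frac{i+1}2-ip}\|b\|_{p,q}^p.$ Since $p>\frac12,$ we may use \eqref{geometric} to get $\|T_\nu\|_{p,q}\leq c_{d,p,q}\|b\|_{p,q}.$ Another application of Lemma \ref{maximal lemma} finishes the proof.
\end{proof}

\section{Orlicz estimates and proof of Theorem \ref{symmetric thm}}\label{orlicz section}

The first part of the next proposition shows that Theorem \ref{main thm} contains \eqref{sz torus} and \eqref{sz space}. The second part is used in Section \ref{weyl section}.

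\begin{prop}\label{orlicz prop} Let $0\leq f\in L_M(X).$
\begin{enumerate}[{\rm (i)}]
\item\label{oa} We have $\|a(f)\|_{1,\infty}\leq c_d\big(\|f\|_{L_M}+\int f(x)\log(1+|x|)dx\big),$ where the integral is omitted if $X=\T^d.$
\item\label{ob} If $f$ is bounded and compactly supported, then $\rho_L(f)\to0$ as $L\to\infty.$
\end{enumerate}
\end{prop}
\begin{proof} All chains are finite, since infinitely many nested cells have at most one common point. Let $\cF$ be a finite family of chains with $a_\Gamma>t.$ In the notation of Lemma \ref{selection lemma},
\begin{equation}\label{counting}
t|\cF|\leq4\sum_{\Gamma\in\cG}a_\Gamma\leq16\sum_{\Gamma\in\cG}|\Gamma|\int_{E_\Gamma}f.
\end{equation}

\eqref{oa} Multiplying $f$ by an integer power of $2$ does not change the chains. We may therefore assume that the expression in brackets lies in $(\frac12,1].$ Apply Young's inequality $rs\leq r\log(e+r)+e^s$ with $r=f/w$ and $s=\delta|\Gamma|.$ We obtain
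$$\delta\sum_{\Gamma\in\cG}|\Gamma|\int_{E_\Gamma}f\leq\int_Xf\log\Big(e+\frac fw\Big)+\sum_{\Gamma\in\cG}e^{\delta|\Gamma|}\int_{E_\Gamma}w.$$
Since $\log(e+f/w)\leq\log(e+f)+\log(1/w),$ the first term is at most $1+2d.$ The second one is at most $c_d.$ Thus, $t|\cF|\leq c_d.$

\eqref{ob} We have $f\leq Kw$ for some $K.$ If $|\Gamma|\geq L$ for all $\Gamma\in\cF,$ then \eqref{counting} and Lemma \ref{selection lemma} \eqref{selc} give $t|\cF|\leq c_dK\sup_{l\geq L}le^{-\delta l}.$ The same bound therefore holds for $\rho_L(f).$
\end{proof}

\begin{proof}[Proof of Theorem \ref{symmetric thm}] Let $f\in E.$ For $i\geq1,$ set
$$y_i=\mu(2\cdot4^{-di},f),\qquad z_i=i4^{-di}y_i.$$
The Lorentz description of $L\log L$ (see \cite[Section 4.6]{BenSh}) and the monotonicity of $\mu(f)$ give
$$\|f\|_{L_M}\leq c_d\int_0^1\mu(s,f)\log\Big(\frac es\Big)ds\leq c_d'\sum_{i\geq1}z_i.$$
It suffices to show that $\sum_{i\in I}z_i\leq c_d\|f\|_E$ for every finite set $I$ of indices with $z_i>0.$

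Fix $0<t<\min_{i\in I}z_i$ and choose integers $n_i\geq0$ with $t<2^{-dn_i}z_i\leq2^dt.$ The dyadic cubes $[2^{-i},2^{1-i})^d,$ $i\in I,$ are disjoint. Divide the $i$-th of them into $2^{dn_i}$ equal dyadic cubes $P.$ In each $P,$ choose a dyadic cube $P'$ whose side is $2^{-i}$ times that of $P.$ The union $G_i$ of these cubes $P'$ has measure $4^{-di}.$ Let $g=\sum_{i\in I}y_i\chi_{G_i}.$

If $i$ is the least index in $I$ with $y_i>s,$ then the measure of $\{g>s\}$ is at most $2\cdot4^{-di},$ and that of $\{|f|>s\}$ is at least $2\cdot4^{-di}.$ Hence, $\mu(g)\leq\mu(f)$ and $\|g\|_E\leq\|f\|_E.$

The integral of $g$ over each of the $i+1$ dyadic cubes between $P'$ and $P$ equals $2^{-dn_i}4^{-di}y_i.$ These cubes belong to a single chain $\Gamma,$ and $a_\Gamma(g)>t.$ Distinct cubes $P$ are disjoint and so give distinct chains. By Theorem \ref{main thm},
$$2^{-d}\sum_{i\in I}z_i\leq t\sum_{i\in I}2^{dn_i}\leq\|a(g)\|_{1,\infty}\leq c_d\|T_g\|_{1,\infty}\leq c_d\|f\|_E.$$
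\end{proof}

\section{Criterion for the Weyl asymptotics}\label{weyl section}

We prove Theorem \ref{weyl thm}, again in all three cases. The starting point is the following essentially classical assertion, which is verified in Appendix \ref{appendix}.

\begin{prop}\label{bounded weyl prop} Formula \eqref{weyl} holds for every bounded compactly supported $f\geq0.$
\end{prop}

\subsection{Auxiliary estimates}

The first lemma says that ordered operators with close asymptotic coefficients have an asymptotically small difference.

\begin{lem}\label{difference lemma} Let $0\leq A\leq B$ be compact operators such that $n\mu(n,A)\to\alpha$ and $n\mu(n,B)\to\beta<\infty.$ For every integer $K\geq2,$ we have
$$\limsup_{n\to\infty}n\mu(n,B-A)\leq4(\beta-\alpha)\log K+\frac{2\beta}K.$$
\end{lem}
\begin{proof} Let $s=\mu(n,B-A).$ Choose a projection $P$ of rank $n$ with $sP\leq B-A$ and set $C=A+sP.$ Take a subspace of dimension $Kn+n$ which contains the range of $P$ and the first $Kn$ eigenvectors of $A.$ Estimating the trace of the compression of $C$ to this subspace, we get
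$$ns+\sum_{k<Kn}\mu(k,A)\leq\sum_{k<Kn+n}\mu(k,C).$$
Use $\mu(k,C)\leq\mu(k,A)+s$ for $k<\frac nK$ and $\mu(k,C)\leq\mu(k,B)$ for all other $k.$ It follows that
$$\Big(n-\Big\lceil\frac nK\Big\rceil\Big)s\leq\sum_{n/K\leq k<Kn}\big(\mu(k,B)-\mu(k,A)\big)+n\mu(Kn,B).$$
As $n\to\infty,$ the right hand side tends to $2(\beta-\alpha)\log K+\beta/K.$ Since $1-\frac1K\geq\frac12,$ the assertion follows.
\end{proof}

The next two lemmas compare the chains of different functions. We speak of $f$-levels and $f$-chains to indicate the function.

\begin{lem}\label{sum lemma} For $0\leq g,h\in L_1(X),$ we have $\rho_{2L}(g+h)\leq16(\rho_L(g)+\rho_L(h)).$
\end{lem}
\begin{proof} Let $\Gamma$ be a $(g+h)$-chain of level $k$ with $|\Gamma|\geq2L$ and $a_\Gamma(g+h)>t.$ One of the two functions, say $g,$ has integral greater than $2^{k-1}$ over the smallest cell of $\Gamma.$ Then every cell of $\Gamma$ has $g$-level $k-1$ or $k.$ Hence, at least half of these cells belong to a single $g$-chain $\Gamma'$ of level $k-1$ or $k.$ We have
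$$|\Gamma'|\geq L,\qquad a_{\Gamma'}(g)\geq2^{k-2}|\Gamma|>\frac t8.$$
By Scholium \ref{chain fact} \eqref{ca}, the chain $\Gamma'$ shares cells with at most one $(g+h)$-chain of each level. It therefore arises from at most two chains $\Gamma.$ So, the number of chains $\Gamma$ is at most $16t^{-1}(\rho_L(g)+\rho_L(h)).$
\end{proof}

\begin{lem}\label{comparison lemma} Let $0\leq f\in L_1(X),$ let $r,L\in\mathbb{N}$ and let $2^{-r}f\leq g\leq f.$ We have
$$\|a(g)\|_{1,\infty}\leq c_d\big(rL\|g\|_1+\rho_L(f)\big).$$
\end{lem}
\begin{proof} Let $\Gamma$ be a $g$-chain of level $k.$ The $f$-level of each of its cells is one of $k,\dots,k+r.$ Those of $f$-level $k+i,$ if there are any, belong to a single $f$-chain $\Gamma_i.$ Set $x_\Gamma^{(i)}=a_{\Gamma_i}(f)$ if $\Gamma_i$ exists and $|\Gamma_i|\geq L,$ and set $x_\Gamma^{(i)}=0$ otherwise.

For fixed $i,$ the map $\Gamma\mapsto\Gamma_i$ is injective. Indeed, two $g$-chains with the same image have equal levels and contain nested cells, so they coincide. Thus, $\|x^{(i)}\|_{1,\infty}\leq\rho_L(f).$

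The cells of $f$-level $k+i$ contribute at most $2^{k+1}|\Gamma_i|$ to $a_\Gamma(g).$ If $|\Gamma_i|\geq L,$ this number is at most $2^{1-i}x_\Gamma^{(i)}.$ Consequently,
$$a_\Gamma(g)\leq(r+1)L2^{k_\Gamma+1}+\sum_{i=0}^r2^{1-i}x_\Gamma^{(i)}.$$
We conclude by Scholium \ref{chain fact} \eqref{cd} and \eqref{geometric}.
\end{proof}

\subsection{Proof of Theorem \ref{weyl thm}}

\begin{proof}[Proof of Theorem \ref{weyl thm}] Write $C_N=T_{f-f_N},$ so that $T_f=T_{f_N}+C_N.$

\eqref{wc}$\Rightarrow$\eqref{wa}. We have $T_f\geq T_{f_N}$ and $\int f_N\to\int f.$ So, Proposition \ref{bounded weyl prop} gives the lower bound in \eqref{weyl}. The same proposition and \eqref{ky fan} give the upper bound.

\eqref{wa}$\Rightarrow$\eqref{wc}. By Proposition \ref{bounded weyl prop} and Lemma \ref{difference lemma},
$$\limsup_{n\to\infty}n\mu(n,C_N)\leq4\kappa_d\|f-f_N\|_1\log K+\frac{2\kappa_d}K\|f\|_1.$$
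Given $\epsilon>0,$ choose first $K$ and then $N_0$ so that the right hand side is less than $\epsilon$ for $N=N_0.$ The operators $C_N$ decrease. Hence, there is $n_0$ such that
$$(n+1)\mu(n,C_N)\leq\epsilon,\quad n\geq n_0,\quad N\geq N_0.$$
Next, $C_N=J_f^\ast P_NJ_f,$ where $P_N$ is multiplication by $\chi_{\{f\neq f_N\}}$ in $L_2(f\,dx).$ Since $J_f$ is compact and $P_N\to0$ strongly, we have $\|C_N\|_\infty\to0.$ This takes care of $n<n_0,$ and $\|C_N\|_{1,\infty}\leq\epsilon$ for large $N.$

\eqref{wc}$\Rightarrow$\eqref{wb}. Lemma \ref{sum lemma} and Theorem \ref{main thm} give
$$\rho_{2L}(f)\leq16\rho_L(f_N)+c_d\|C_N\|_{1,\infty}.$$
Let $L\to\infty,$ using Proposition \ref{orlicz prop} \eqref{ob}, and then let $N\to\infty.$

\eqref{wb}$\Rightarrow$\eqref{wc}. Fix $r,L\in\mathbb{N}$ and set $g=2^{-r}f_N+(f-f_N).$ We have $2^{-r}f\leq g\leq f$ and $f-f_N\leq g.$ For large $N,$ we also have $\|g\|_1\leq2^{1-r}\|f\|_1.$ By Theorem \ref{main thm} and Lemma \ref{comparison lemma},
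$$\limsup_{N\to\infty}\|C_N\|_{1,\infty}\leq c_d\big(r2^{-r}L\|f\|_1+\rho_L(f)\big).$$
Let $r\to\infty$ and then $L\to\infty.$
\end{proof}

\section{Proof of Theorem \ref{schrodinger thm}}\label{schrodinger section}

In this section, we work in case (H). The definitions of $J_f$ and $n_f(t)$ make sense for every $0\leq f\in L_1^{\rm loc}(\R^d).$

\begin{lem}\label{closability lemma} Let $0\leq f\in L_1^{\rm loc}(\R^d).$ If $n_f(t)<\infty$ for some $t>0,$ then $J_f$ is bounded and $f\in L_1(\R^d).$
\end{lem}
\begin{proof} Consider the form $t\|u\|_{\cH}^2-\int f|u|^2$ on $C_c^\infty(\R^d)$ and a negative definite subspace $F$ of maximal dimension. Let $Z$ be the orthogonal complement of $F$ with respect to this form. Then $C_c^\infty(\R^d)=Z+F$ and, by maximality, the form is nonnegative on $Z.$ That is, $J_f$ is bounded on $Z.$

For every cell $R$ which is a cube, \eqref{global majorant} and the Cauchy-Schwarz inequality give $\int_R|u|\leq c_{d,R}\|u\|_{\cH}.$ Thus, a sequence in $C_c^\infty(\R^d)$ which tends to $0$ in $\cH$ has a subsequence which tends to $0$ almost everywhere. It follows that $J_f$ is closable. The domain of its closure contains $\overline Z+F,$ which is both closed and dense in $\cH.$ By the closed graph theorem, $J_f$ is bounded.

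By \eqref{eta}, we have $\|\eta_N\|_{\cH}\leq c_d$ and, therefore, $\int_{[-2^N,2^N]^d}f\leq c_d^2\|J_f\|_\infty^2$ for all $N.$
\end{proof}

\begin{proof}[Proof of Theorem \ref{schrodinger thm}] We have $\|u\|_{\cH}\geq\|(-\Delta)^{\frac d4}u\|_2,$ with equality on the kernel of $\lambda.$ Hence,
\begin{equation}\label{birman schwinger}
n_f(\alpha^{-1})\leq N_-(\alpha f)\leq1+n_f(\alpha^{-1}),\quad\alpha>0.
\end{equation}
By Lemma \ref{closability lemma} and \eqref{birman schwinger}, we have $N_-(\alpha f)=O(\alpha^p)$ if and only if $f\in L_1(\R^d)$ and $T_f\in\cL_{p,\infty}.$ When this is so, $N_-(\alpha f)\leq1+\alpha^p\|T_f\|_{p,\infty}^p.$ Now, \eqref{sa} follows from case (H) of Theorem \ref{main thm}.

Similarly, for $f\in L_1(\R^d),$ we have $\alpha^{-1}N_-(\alpha f)\to\kappa_d\int f$ if and only if $T_f$ is bounded and $t\,n(t,T_f)\to\kappa_d\int f$ as $t\to0.$ The latter is a restatement of \eqref{weyl}. So, \eqref{sb} follows from case (H) of Theorem \ref{weyl thm}.
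\end{proof}

\appendix

\section{Weyl asymptotics for bounded functions}\label{appendix}

We use the following special case of the Birman-Solomyak asymptotic formula for pseudodifferential operators of negative order \cite{BS77} (see also \cite{Roz,SZconnes,Ponge}).

\begin{thm}\label{classical weyl} In cases {\rm (T)} and {\rm (E)}, formula \eqref{weyl} holds for every $0\leq f\in C_c^\infty(X).$
\end{thm}

\begin{proof}[Proof of Proposition \ref{bounded weyl prop}] In all three cases, $T_f\in\cL_{1,\infty}$ by Theorem \ref{main thm} and Proposition \ref{orlicz prop} \eqref{oa}.

Consider cases (T) and (E). Let $g_j\geq0$ be mollifications of $f.$ They converge to $f$ in $L_2$ and are supported in a fixed compact set. By the two results just quoted, $\|T_{|f-g_j|}\|_{1,\infty}\to0.$ We have
$$T_f\leq T_{g_j}+T_{|f-g_j|},\qquad T_{g_j}\leq T_f+T_{|f-g_j|}.$$
Thus, \eqref{weyl} follows from Theorem \ref{classical weyl} and the two versions of \eqref{ky fan}.

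Consider case (H), and let $T_f^E$ denote the operator of case (E). By \eqref{birman schwinger}, whose proof uses only the definitions,
$$n(t,T_f^E)\leq N_-(t^{-1}f)\leq1+n(t,T_f).$$
This gives the lower bound in \eqref{weyl}.

For the upper bound, fix $K>0$ and let $P=\chi_{[0,K)}(|\nabla|).$ Write $J_f=J'+J'',$ where $J'u=u-Pu$ and $J''u=Pu$ for $u\in C_c^\infty(\R^d).$ We have
$$\|(1-\Delta)^{\frac d4}(u-Pu)\|_2\leq(1+K^{-2})^{\frac d4}\|u\|_{\cH}.$$
Hence, $J'$ and $J''$ are bounded, and $\mu(n,J')^2\leq(1+K^{-2})^{\frac d2}\mu(n,T_f^E).$

By the Cauchy-Schwarz inequality, $\|\partial^\gamma Pu\|_\infty\leq c_{d,K}\|u\|_{\cH}$ for $|\gamma|=d.$ Divide a cube containing the support of $f$ into $r^d$ equal cubes. Require that all derivatives of $Pu$ of orders $0,\dots,d-1$ vanish at their centres. Under these at most $c_dr^d$ linear conditions, Taylor's formula gives $|Pu|\leq c_{d,K,f}r^{-d}\|u\|_{\cH}$ on the support of $f.$ Consequently, $\mu(n,J'')^2=O(n^{-2}).$

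Now apply \eqref{ky fan} to the right hand side of
$$T_f\leq(1+\epsilon)(J')^\ast J'+(1+\epsilon^{-1})(J'')^\ast J''$$
and let $\epsilon\to0.$ We obtain
$$\limsup_{n\to\infty}n\mu(n,T_f)\leq(1+K^{-2})^{\frac d2}\kappa_d\int f.$$
Since $K$ is arbitrary, the proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ARS} N. Arcozzi, R. Rochberg, E. Sawyer, {\it Carleson measures for analytic Besov spaces.} Rev. Mat. Iberoamericana {\bf 18} (2002), 443--510.

\bibitem{BenSh} C. Bennett, R. Sharpley, {\it Interpolation of operators.} Academic Press, 1988.

\bibitem{BeLo} J. Bergh, J. L\"ofstr\"om, {\it Interpolation spaces. An introduction.} Springer, 1976.

\bibitem{BL} M. Birman, A. Laptev, {\it The negative discrete spectrum of a two-dimensional Schr\"odinger operator.} Comm. Pure Appl. Math. {\bf 49} (1996), 967--997.

\bibitem{BS67} M. Birman, M. Solomyak, {\it Piecewise polynomial approximations of functions of the classes $W_p^\alpha.$} Mat. Sb. {\bf 73} (1967), 331--355.

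\bibitem{BS77} M. Birman, M. Solomyak, {\it Asymptotic behavior of the spectrum of pseudodifferential operators with anisotropically homogeneous symbols.} Vestnik Leningrad. Univ. (1977), no. 13, 13--21.

\bibitem{Cwikel} M. Cwikel, {\it Weak type estimates for singular values and the number of bound states of Schr\"odinger operators.} Ann. of Math. {\bf 106} (1977), 93--100.

\bibitem{EHL} W. D. Evans, D. J. Harris, J. Lang, {\it The approximation numbers of Hardy-type operators on trees.} Proc. London Math. Soc. {\bf 83} (2001), 390--418.

\bibitem{FL} R. Frank, A. Laptev, {\it Bound on the number of negative eigenvalues of two-dimensional Schr\"odinger operators on domains.} arXiv:1712.03167.

\bibitem{GN} A. Grigor'yan, N. Nadirashvili, {\it Negative eigenvalues of two-dimensional Schr\"odinger operators.} Arch. Ration. Mech. Anal. {\bf 217} (2015), 975--1028.

\bibitem{GNY} A. Grigor'yan, Yu. Netrusov, S.-T. Yau, {\it Eigenvalues of elliptic operators and geometric applications.} Surveys in Differential Geometry IX (2004), 147--217.

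\bibitem{KS} M. Karuhanga, E. Shargorodsky, {\it On negative eigenvalues of two-dimensional Schr\"odinger operators with singular potentials.} arXiv:1912.05447.

\bibitem{LS12} A. Laptev, M. Solomyak, {\it On the negative spectrum of the two-dimensional Schr\"odinger operator with radial potential.} Comm. Math. Phys. {\bf 314} (2012), 229--241.

\bibitem{LS13} A. Laptev, M. Solomyak, {\it On spectral estimates for two-dimensional Schr\"odinger operators.} J. Spectr. Theory {\bf 3} (2013), 505--515.

\bibitem{LZ} S. Liu, X. Zhang, {\it Cwikel estimates and Weyl's laws for $L\log L$ potentials on quantum tori.} arXiv:2610.20373.

\bibitem{NS} K. Naimark, M. Solomyak, {\it Eigenvalue estimates for the weighted Laplacian on metric trees.} Proc. London Math. Soc. {\bf 80} (2000), 690--724.

\bibitem{NR} M. Nursultanov, G. Rozenblum, {\it Negative eigenvalue estimates for polyharmonic Schr\"odinger operators with measure-potentials: the subcritical case.} arXiv:2607.20098.

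\bibitem{Ponge} R. Ponge, {\it Weyl's laws and Connes' integration formulas for matrix-valued $L\log L$-Orlicz potentials.} arXiv:2107.13605.

\bibitem{RS} R. Rochberg, S. Semmes, {\it Nearly weakly orthonormal sequences, singular value estimates, and Calder\'on-Zygmund operators.} J. Funct. Anal. {\bf 86} (1989), 237--306.

\bibitem{Roz} G. Rozenblum, {\it Eigenvalues of singular measures and Connes' noncommutative integration.} J. Spectr. Theory {\bf 12} (2022), 259--300.

\bibitem{RSh} G. Rozenblum, E. Shargorodsky, {\it Eigenvalue estimates and asymptotics for weighted pseudodifferential operators with singular measures in the critical case.} In: Partial differential equations, spectral theory, and mathematical physics, EMS Press, 2021.

\bibitem{Shar} E. Shargorodsky, {\it On negative eigenvalues of two-dimensional Schr\"odinger operators.} Proc. London Math. Soc. {\bf 108} (2014), 441--483.

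\bibitem{Sol94} M. Solomyak, {\it Piecewise-polynomial approximation of functions from $H^l((0,1)^d),$ $2l=d,$ and applications to the spectral theory of the Schr\"odinger operator.} Israel J. Math. {\bf 86} (1994), 253--275.

\bibitem{Sol95} M. Solomyak, {\it Spectral problems related to the critical exponent in the Sobolev embedding theorem.} Proc. London Math. Soc. {\bf 71} (1995), 53--75.

\bibitem{SZ} F. Sukochev, D. Zanin, {\it Cwikel-Solomyak estimates on tori and Euclidean spaces.} arXiv:2008.04494.

\bibitem{SZopt} F. Sukochev, D. Zanin, {\it Optimality of Cwikel-Solomyak estimates in Orlicz spaces.} arXiv:2208.05084.

\bibitem{SZconnes} D. Zanin, F. Sukochev, {\it Connes integration formula: a constructive approach.} Funct. Anal. Appl. {\bf 57} (2023).

\end{thebibliography}

\end{document}
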